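\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bq}{\mathbb Q}
\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbf E}
\newcommand{\p}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{Regulators of regular arithmetic schemes at $s=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

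\begin{abstract}
The Weil-\'etale description of the zeta function of a regular arithmetic scheme at $s=0$, and its comparison with the Tamagawa number conjecture, rest on three conjectures: finite generation of \'etale motivic cohomology, vanishing of certain Bloch--Kato Selmer groups, and bijectivity of Beilinson's regulator. We prove that the third follows from the first two. If these hold in dimension at most $2d-2$, then the regulator conjecture holds in every degree for all regular proper flat schemes of dimension $d$. The main step is an unconditional analogue of Dirichlet's unit theorem for the Milnor $K$-theory of function fields of arbitrary dimension.
\end{abstract}
\maketitle

\section{Introduction}

Lichtenbaum \cite{Li} proposed that the order and the leading coefficient of $\zeta(\X,s)$ at $s=0$ should be Euler characteristics of a Weil-\'etale cohomology of $\X$. For regular schemes, Morin \cite{Mo} constructed this cohomology and related the proposal to the classical conjectures on $L$-values. His results depend on three hypotheses. Let $\X$ be regular, connected, of dimension $d$, and proper over $\Spec(\bz)$.

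\begin{conj}[Lichtenbaum]\label{L}
$H^i(\X_{et},\bz(d))$ is finitely generated for $i\le 2d$.
\end{conj}

\begin{conj}[Bloch--Kato]\label{BK}
$H^1_f(\bq,H^i(\X_{\overline\bq},\bq_l))=0$ for all $i$ and all primes $l$.
\end{conj}

Put $\X_\infty=\X(\bc)/G_\br$. Poincar\'e duality identifies $H_{\mathcal D}^{2d-1-m}(\X_{/\br},\br(d))$ with $H_m(\X_\infty,\br)$, so Beilinson's regulator is a map
$$\rho_m:H^{2d-1-m}(\X,\bq(d))_\br\longrightarrow H_m(\X_\infty,\br).$$

\begin{conj}[Beilinson]\label{B}
If $\X$ is flat, then $\rho_m$ is bijective for $m\ge1$, and $\rho_0$ is an isomorphism onto the classes of degree zero.
\end{conj}

Conjecture \ref{L} yields the perfect complex $R\Gamma_{W,c}(\X,\bz)$ of \cite[Theorem 1.3]{Mo}. Conjectures \ref{L} and \ref{B} are the standing hypotheses of \cite[Theorem 1.5]{Mo}, whose last part also uses Conjecture \ref{BK}. Flach and Morin \cite{FM2} extended the theory to all integers, again with Beilinson's conjecture as a separate hypothesis. Beshenov \cite{Bs} extended the construction to singular schemes at negative integers.

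The first two conjectures imply that the source and target of $\rho_m$ have the same dimension for $m\ge1$. They do not visibly prevent its determinant from vanishing. In the classical cases \cite{Bo,Be} non-vanishing comes from automorphic forms; see \cite{DJZ} for numerical evidence. Our first main result shows that it is nevertheless a consequence of these conjectures.

\begin{thm}\label{main}
Let $d\ge2$. Assume Conjectures \ref{L} and \ref{BK} for regular projective arithmetic schemes of dimension at most $2d-2$. Then Conjecture \ref{B} holds for every regular proper flat arithmetic scheme of dimension at most $d$.
\end{thm}

Beilinson's conjecture can therefore be removed from \cite[Theorem 1.5]{Mo}.

\begin{cor}
Under the same assumption, let $\X$ be regular, projective and flat, of dimension at most $d$.
\begin{itemize}
\item The regulator induces isomorphisms $H^i_{W,c}(\X,\bz)\otimes\br\simeq H^i_{W,c}(\X,\tilde\br)$, and parts \emph{(1)--(3)} of \cite[Conjecture 1.1]{Mo} hold for $\X$.
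\item The Weil-\'etale formula for $\mathrm{ord}_{s=0}\zeta(\X,s)$ is equivalent to Soul\'e's conjecture.
\item If $\X$ is smooth over a number ring, the Weil-\'etale formula for $\zeta^*(\X,0)$ is equivalent to the Tamagawa number conjecture for $\bigoplus_ih^i(\X_\bq)[-i]$.
\end{itemize}
\end{cor}

The second main result is unconditional. A valuation $v$ of a field $K$, with value group $\Gamma_v$, defines a map
$$K^M_q(K)_\br\longrightarrow\textstyle\bigwedge^q(\Gamma_v)_\br,\qquad\{a_1,\dots,a_q\}\longmapsto v(a_1)\wedge\dots\wedge v(a_q).$$
We call an element \emph{tropically trivial} if all these maps kill it. For a number field and $q=1$, such elements form $\cO_K^\times\otimes\br$.

\begin{thm}\label{symbols}
Let $X$ be a smooth, projective, geometrically connected variety of dimension $m\ge1$ over $\bq(i)$. Let $L$ be an ample line bundle and $\gamma\in H^m(X(\bc),\br)$. There are a finite union $D$ of smooth divisors belonging to powers of $L$, and a real combination $\alpha$ of symbols of $m+1$ units on $X-D$, such that $\alpha$ is tropically trivial and its regulator is $\gamma|_{X-D}$.
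\end{thm}

Section \ref{s2} deduces Theorem \ref{main} from Theorem \ref{symbols} by induction on $m$: Conjecture \ref{B} in lower degrees forces $\alpha$ to extend to a regular model. In Section \ref{s3} we realize $\gamma$ on any sufficiently large general configuration of divisors. In Section \ref{s4} we combine many configurations so that their contributions at finite places cancel. For this we use divisors that meet only at small primes, which produces far more symbols than conditions. The Appendix supplies the necessary analytic number theory.

Several ideas are borrowed. The count just described is that of the number field sieve, randomized as in \cite{LV}. The spectral argument is modelled on Garland's method \cite{Ga}, and uses Grothendieck's inequality as in \cite{AC}. The treatment of small primes and of correlations follows \cite{GT}, the large sieve is of the type of \cite{DK}, and the use of thimbles is close to \cite{Sn}. Over finite fields, geometric consequences of finite generation were obtained by Kahn \cite{Ka}.

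We do not prove any of the three conjectures unconditionally, and Theorem \ref{main} uses its hypotheses for schemes other than $\X$. One would like to deduce Conjecture \ref{BK} from Conjecture \ref{L} as well. We do not do so here.

\medskip
\noindent{\bf Notations.} Arithmetic schemes are separated and of finite type over $\bz$; they may have positive characteristic. We put $F=\bq(i)\subset\bc$ and $\cO=\bz[i]$. The absolute norm is $\N$, and $\E$ denotes expectation.

\section{From symbols to regulators}\label{s2}

\subsection{Extension of symbols}
Holmstrom and Scholbach \cite{HS} represent the regulator by a map $H_B\otimes\br\to H_{\mathcal D}$ of Beilinson motives over $\Spec(\bz)$. Let $\widehat H$ be its fibre. For $p:\Y\to\Spec(\bz)$, the functor $\mathrm{Hom}(p_!\mathbf 1,-(1)[2-q])$ gives an exact sequence
$$\cdots\to\widehat M_q(\Y)\to M_q(\Y)\to M^{\mathcal D}_q(\Y)\to\widehat M_{q-1}(\Y)\to\cdots.$$
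We use the following standard properties \cite{CD,HS}. The three theories are covariant for proper maps and have localization sequences. On regular schemes they are also contravariant, and $\pi_*\pi^*=\deg\pi$ for an alteration $\pi$. If $\Y$ is regular of dimension $n$, then $M_q(\Y)=H^{2n-q}(\Y,\bq(n))_\br$. At a generic point of dimension $q$ this becomes $K_q^M\otimes\br$, and the boundary maps are tame symbols. For $\Y$ regular and projective we have
\begin{equation}\label{hat}
0\to\mathrm{Coker}\,\rho_q\to\widehat M_q(\Y)\to\mathrm{Ker}\,\rho_{q-1}\to0 .
\end{equation}

Let $\mathbf H(m)$ be the following statement: \emph{for $1\le q\le m$ and every regular projective $\Y$ of dimension at most $q$, the map $\rho_{q-1}$ is injective, and $\rho_q$ is surjective if $q<m$.}

\begin{lem}\label{detect}
Assume $\mathbf H(m)$. Let $0\le q\le m$, let $\Y$ be projective of dimension at most $q$, and let $z\in\widehat M_q(\Y)$ be tropically trivial at all generic points of dimension $q$. Then $z=0$ if $q<m$, and $z$ maps to zero in $M_m(\Y)$ if $q=m$.
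\end{lem}

\begin{proof}
Tropical triviality is preserved by field extensions. It is also preserved by tame symbols, as one sees by composing valuations. We use induction on $q$, and then on $\dim\Y$. The case $q=0$ is clear.

Take $\Y$ reduced and choose a regular projective alteration $\pi:\Y'\to\Y$ \cite{dJ}. Let $\mathcal V'\to\mathcal V$ be its restriction to a dense regular open set over which it is finite and flat. Put $z'=\pi^*(z|_{\mathcal V})/\deg\pi$. The boundary of $z'$ in $\widehat M_{q-1}(\Y'-\mathcal V')$ vanishes by induction, so $z'$ extends to some $z''\in\widehat M_q(\Y')$. The conclusion holds for $z''$ by \eqref{hat}. It holds for $z-\pi_*z''$ because this class comes from $\Y-\mathcal V$, which has smaller dimension.
\end{proof}

For $X$ smooth and projective over $\bq$, let $H^i_M(X_{/\bz},\bq(n))$ be Scholl's integral subspace \cite{Sc}. It is functorial for correspondences, and it is the image of the motivic cohomology of any regular proper flat model.

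\begin{prop}\label{prim}
Assume $\mathbf H(m)$, and let $X$, $L$ be as in Theorem \ref{symbols}. Then the regulator maps $H_M^{m+1}(X_{/\bz},\bq(m+1))_\br$ onto $H^m(X(\bc),\br)/c_1(L)H^{m-2}(X(\bc),\br)$.
\end{prop}

\begin{proof}
Given $\gamma$, take $D$ and $\alpha$ from Theorem \ref{symbols}. Let $\X'$ be a regular projective alteration of a model of $X$. Let $\Y\subset\X'$ consist of the closure of the preimage of $D$, together with enough fibres that $\alpha\in M_{m+1}(\X'-\Y)$. The regulator of $\alpha$ extends to $\X'$, so the boundary of $\alpha$ in $M_m(\Y)$ lifts to $\widehat M_m(\Y)$. This boundary is zero by Lemma \ref{detect}.

Extend $\alpha$ to $\X'$, push its generic fibre forward to $X$, and divide by the degree. We obtain an integral class whose regulator agrees with $\gamma$ on $X-D$. By \cite[8.2.8]{De}, the difference is a sum of Gysin images of the groups $H^{m-2}(D_i)$, where the $D_i$ are the smooth ample divisors composing $D$. By weak Lefschetz these images lie in $c_1(L)H^{m-2}(X(\bc),\br)$.
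\end{proof}

\subsection{Relation to $l$-adic cohomology}
In the rest of this section we assume Conjectures \ref{L} and \ref{BK} for regular projective schemes of dimension at most $d_0=2d-2$.

\begin{lem}\label{ladic}\
\begin{enumerate}
\item Let $\Y$ be regular, connected and projective, of dimension at most $d_0$. Then $\rho_0$ is injective, and the source and target of $\rho_m$ have the same dimension for $m\ge1$.
\item Let $X/\bq$ be smooth and projective, $\dim X<n\le d_0$, and $2n-2-i\ge1$. For almost all $l$, the Abel--Jacobi map is an isomorphism
$$H_M^{i+1}(X_{/\bz},\bq(n))\otimes\bq_l\simeq H^1_f(\bq,H^i(X_{\overline\bq},\bq_l(n))),$$
and both sides have the dimension of $H^i(X(\bc),\br(n-1))^+$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n=\dim\Y$. By \cite[Section 2.3]{Mo}, duality gives
$$H^{2n-1-m}(\Y,\bq(n))\otimes\bq_l\simeq H^{m+2}(\overline\Y_{et},\bq_l)^*\qquad(m\ge0).$$
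In positive characteristic these groups vanish, by weights.

Let $\Y$ be flat with good reduction at $l$, and put $V^j=H^j(\Y_{\overline\bq},\bq_l)$. By \cite[Proposition 9.1]{FM1},
$$R\Gamma(\overline\Y_{et},\bq_l)\simeq\bigoplus_jR\Gamma_f(\bq,V^j)[-j].$$
(The local invariant cycle theorem needed there is proved in \cite[Section 10]{FM1} at primes $p\ne l$. Its conjectural analogue at $p=l$ is known in the case of good reduction.) Conjecture \ref{BK} now gives $H^{m+2}(\overline\Y_{et},\bq_l)=H^2_f(\bq,V^m)$. By \cite[II.2.2]{FP} this group is dual to $H^1_f(\bq,V^{m*}(1))$ and has dimension $\dim(V^m)^+-\dim H^0(\bq,V^m)$. The same holds for direct summands of $V^m$. Over the locus where $\Y$ is smooth and $l$ is invertible, the duality used above is Artin--Verdier duality. So the resulting map to $H^1_f(\bq,V^{m*}(1))$ is the Abel--Jacobi map.

The image of $\rho_0$ is the hyperplane of degree zero. Indeed, $\rho_0$ factors through push-forward to the ring of constants, this push-forward is surjective because $\Y$ has a multisection, and Dirichlet's theorem applies. This proves (1). For (2), take $\Y=\X'\times\mathbb P^{n-1-\dim X}$, with $\X'$ a regular projective alteration of a model of $X$, and pass to a direct summand.
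\end{proof}

\subsection{Proof of Theorem \ref{main}}
We show that
\begin{equation}\label{reg}
H_M^{i+1}(X_{/\bz},\bq(n))_\br\longrightarrow H^i(X(\bc),\br(n-1))^+
\end{equation}
is bijective whenever $\dim X<n\le d_0$ and $m=2n-2-i$ lies in $[1,d_0]$. By Lemma \ref{ladic}, injectivity and surjectivity are equivalent. We use induction on $m$, and then on $\dim X$. The first induction and Lemma \ref{ladic}(1) give $\mathbf H(m)$. The case $\dim X=0$ is Borel's theorem \cite{Bo,Bu}. Otherwise let $Y$ be a smooth hyperplane section of $X$.

If $i>\dim X$, the Gysin map $H^{i-2}(Y)\to H^i(X)$ is onto, so \eqref{reg} is surjective by induction. If $i<\dim X$, then $H^i(X_{\overline\bq},\bq_l)\to H^i(Y_{\overline\bq},\bq_l)$ is a split injection of Galois modules, by the Lefschetz theorems. By Lemma \ref{ladic}(2), restriction to $Y$ is injective on the source of \eqref{reg}. Hence \eqref{reg} is injective by induction.

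Let $i=\dim X\ge1$. We prove surjectivity. By transfer we may assume that $X$ is connected and that its field of constants $F'$ contains $F$. Let $X_1$ be a smooth linear section of dimension $i$ of the Weil restriction of $X$ from $F'$ to $F$. It is geometrically connected. By the theorems of Lefschetz and K\"unneth, the correspondence $X_1\leftarrow X_{1,F'}\to X$ is surjective on $H_i$. So we may replace $X$ by $X_1$.

Put $a=n-1-i$. The variety $X_2=X\times(\mathbb P^1\times\mathbb P^1)^a$ has dimension $m$. Let $\lambda$ be a hyperplane class on $X$, and let $h_j,h_j'$ be the two rulings of the $j$-th quadric. The map
$$H^m(X_2)\to H^i(X),\qquad\xi\mapsto\mathrm{pr}_*\Bigl(\xi\prod_j(h_j-h_j')\Bigr)$$
is surjective and induced by a correspondence. Since $(h_j+h_j')(h_j-h_j')=0$, it sends multiples of the ample class $\lambda+\sum(h_j+h_j')$ to multiples of $\lambda$. By Proposition \ref{prim}, \eqref{reg} is therefore surjective modulo $\lambda H^{i-2}(X)$. This subspace comes from a hyperplane section, so it lies in the image by induction.

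Let now $\X$ be regular, projective and flat, of dimension at most $d$. The target of $\rho_m$ vanishes for $m>d_0$, so Lemma \ref{ladic}(1) and what precedes give Conjecture \ref{B} for $\X$. If $\X$ is only proper, its regulators are direct summands of those of a projective alteration, and the image of $\rho_0$ is found as before. \qed

\section{Symbols at the archimedean place}\label{s3}

\subsection{Tuples and grids}
Fix $X$, $L$, $\gamma$ as in Theorem \ref{symbols}. From now on $d=m+1$. Embed $X$ in a projective space by a power of $L$. Let $\X$ be its closure over $\cO$ and $e$ its degree. After a sufficiently divisible Veronese embedding, $e\ge5$ and the following hold.
\begin{itemize}
\item Every closed fibre of $\X$ carries $d$ linear forms without a common zero.
\item For every smooth linear section of $X$ of positive dimension, the vanishing cycles of its hyperplane sections are nonzero in real homology.
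\end{itemize}
The first property initially fails for only finitely many fibres. The second holds because the middle Betti numbers of proper linear sections tend to infinity, and vanishing cycles are conjugate.

A \emph{tuple} is a list $\sigma=(f_1,\dots,f_d)$, where $f_1,\dots,f_m$ are linear forms and $f_d$ has degree $N=4e$. The index $j$ is the \emph{colour} of $f_j$. A \emph{face} is a tuple with one entry omitted. We write $\Z_\sigma$ and $\Z_\tau$ for zero schemes in $\X$, and $\Res(\sigma)$ for the resultant on $\X$, normalized as a primitive polynomial over $\cO$.

A finitely supported real function $c$ on tuples is \emph{closed} if $\sum_{\sigma\supset\tau}c_\sigma=0$ for every face $\tau$. In that case
$$\alpha(c)=\sum_\sigma c_\sigma\{f_1/\ell,\dots,f_m/\ell,f_d/\ell^N\}$$
does not depend on the linear form $\ell$, and is a combination of symbols $\{f_1/f_1',\dots,f_d/f_d'\}$.

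A \emph{grid} $b$ consists of $r$ forms of each colour. It contains $r^d$ tuples, its \emph{cells}, indexed by $\{1,\dots,r\}^d$. Let $B$ be the connected manifold of complex grids whose divisors are smooth and have normal crossings. Let $V_b\subset X(\bc)$ be the complement of these divisors.

A closed function $c$ on cells has a regulator $\eta_c(b)\in H^m(V_b,\br)$. The regulator of a symbol of units $a_j$ is represented by a universal polynomial in $\log|a_j|$, $d\log|a_j|$ and $d\arg a_j$, compatibly with residues \cite{Go}. Hence $\eta_c$ is a real analytic section of a local system on $B$. Its period on a small torus around a complex point $z$ of $\Z_\tau$, for a face $\tau$, is a nonzero constant times
\begin{equation}\label{torus}
\sum_{\sigma=(\tau,f)}c_\sigma\log|f(z)| .
\end{equation}

\subsection{Realization of $\gamma$}
\begin{prop}\label{arch}
For $r$ large, there are $b^0\in B$ and closed functions $c(b)$, continuous in $b$ near $b^0$, such that $\eta_{c(b)}(b)=\gamma|_{V_b}$ and $c_\sigma(b^0)\ne0$ for all cells $\sigma$. For every face $\tau$,
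\begin{equation}\label{poisson}
\sum_{\sigma\supset\tau}c_\sigma(b)\log|\Res(\sigma)|=0 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} Closed functions form a space of dimension $(r-1)^{m+1}$, whereas $\dim H^m(V_b)=O(r^m)$. So $c\mapsto\eta_c(b)$ has a kernel for large $r$. Let $n$ be its maximal rank. For some cell $\sigma$, this rank is attained on the subspace $c_\sigma=0$. By symmetry this is true for every cell, and by analyticity it is true on a dense open subset of $B$. Fix $\sigma$, and choose $c_1,\dots,c_n$ vanishing at $\sigma$ with $\Xi=\eta_{c_1}\wedge\dots\wedge\eta_{c_n}\not\equiv0$. Then $\eta_c\wedge\Xi\equiv0$ for all $c$.

\emph{Step 2.} Consider a general grid for which the divisors $D_1,\dots,D_d$ of $\sigma$ have a common point. Any $m$ of them are transversal there, and there is no other degeneracy. For nearby grids, let $z$ be the nearby point of $D_1\cap\dots\cap D_m$. Then $t=f_d(z)$ is a local holomorphic coordinate.

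For $t\ne0$, the part of $\bigcup D_j$ in a fixed small ball has the homotopy type of the boundary of an $m$-simplex. This simplex defines a class $\delta\in H_m(X,\bigcup D_j)$. By Poincar\'e duality, its image in $H^m(V_b)$ spans the kernel of restriction to the outside of the ball. Therefore $H_m(V_b)$ is spanned by the torus around $z$, on which $\delta=\pm1$, and by fixed cycles outside the ball. Periods on the latter are analytic across $t=0$. By \eqref{torus},
$$\eta_c=\text{const}\cdot c_\sigma\log|t|\,\delta+(\text{a section analytic across }t=0),$$
with a nonzero constant. Since $\log|t|$ is not a quotient of analytic functions, $\delta\wedge\Xi=0$. By analytic continuation the same holds for every parallel transport of $\delta$.

\emph{Step 3.} Put $Z_j=X\cap D_1\cap\dots\cap D_j$ and $Z_j'=Z_j\cap\bigcup_{i>j}D_i$. Let $\Delta_0\subset H_m(Z_0,Z_0')$ be the span of the transports of $\delta$. Here we may transport in the space of tuples, since paths lift to $B$ after a small perturbation. Let $\Delta_j\subset H_{m-j}(Z_j,Z_j')$ be the image of $\Delta_0$ under successive boundary maps. These are local systems.

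We claim that $\Delta_j$ contains the image of $H_{m-j}(Z_j)$. For $j=m$, the class $\delta$ maps to a point, and monodromy permutes the points transitively. Assume the claim for $j+1$, and move $D_{j+1}$ in a general Lefschetz pencil on $Z_j$. If $\Theta$ is a thimble, the corresponding relative Picard--Lefschetz transformation is
$$\lambda\longmapsto\lambda\pm(\partial\lambda\cdot\partial\Theta)\,\Theta .$$
The vanishing cycle $\partial\Theta$ is nonzero in $H_{m-j-1}(Z_{j+1})$. So the intersection number is nonzero for some $\lambda\in\Delta_j$, and $\Theta\in\Delta_j$. Thimbles span $H_{m-j}(Z_j,Z_{j+1})$ \cite{La}, which proves the claim.

Thus $\gamma\wedge\Xi\equiv0$. Near a general $b^0$, the solutions of $\eta_c(b)=\gamma|_{V_b}$ form a continuous family of nonempty affine spaces. By Step 1, no coordinate $c_\sigma$ is constant on them. This gives $c(b)$. Finally $\gamma$ vanishes on small tori, so the sums \eqref{torus} vanish. Adding them over $z$ gives \eqref{poisson}, by the product formula for resultants.
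\end{proof}

\section{Symbols at the finite places}\label{s4}

\subsection{Friable tuples}
Asymptotic notation refers to a parameter $y\to\infty$. Put $\cL=\log y$. Let $\omega\to\infty$ be an integer with $W=\omega!\le\cL^{1/10}$. Choose a tuple $(f_j^0)$ without common zero on $\X$ modulo $W$. Fix a large integer $h$, to be constrained in the Appendix, such that
$$S=2e(h+100Nm)\qquad\text{and}\qquad k=2S/3$$
are integers. Put $T_j=y^{100}$ for $j\le m$ and $T_d=y^h$. To the $i$-th form $b^0_{ji}$ of colour $j$ in $b^0$ we attach the \emph{box} of forms $f$ over $\cO$ with
$$f\equiv f_j^0\pmod W,\qquad\|f/T_j-b^0_{ji}\|\le1/\omega .$$
A box is equidistributed, with relative error $O(y^{-20})$, modulo any ideal prime to $W$ of norm at most $y^{20}$.

Rescaling a whole colour does not change $\alpha(c)$. So every grid $b$ taken from the boxes has a closed function $c(b)=c(b^0)+o(1)$ with the properties in Proposition \ref{arch}. Its cells satisfy
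$$S(\sigma):=\log|\Res(\sigma)|^2/\cL=S+o(1).$$

Let $\mathcal P$ be the set of points $x\in\X(\cO/\p)$ with $y<\N\p\le y^2$. Write $\N x=\N\p$ and $s(x)=\log\N x/\cL$. A tuple $\sigma$ is \emph{friable} if $\Z_\sigma$ is reduced and consists of $k$ points of $\mathcal P$ over distinct primes. In that case $S(\sigma)=\sum_{x\in\Z_\sigma}s(x)$.

Let $\phi(s)=1/s$ on $[1,2]$ and $\phi=0$ elsewhere. For $Z\subset\mathcal P$ with $|Z|\le2$, put
$$\varrho(Z)=\frac{k!}{(k-|Z|)!}\cdot\frac{\phi^{*(k-|Z|)}\bigl(S-\sum_{x\in Z}s(x)\bigr)}{\phi^{*k}(S)} .$$
Let $\E_Z$ refer to independent forms, each uniform in its box subject to vanishing on $Z$. The next result is proved in the Appendix.

\begin{prop}\label{corr}
Fix a cell. There are a function $w\ge0$ on the product of its boxes, supported on friable tuples, and a set of $y^{o(1)}$ exceptional primes, with the following property. Let $Z$ consist of at most two points of $\mathcal P$ over distinct non-exceptional primes. Let $\sigma_1,\dots,\sigma_q$, with $q\le4$, be tuples made from a family of independent random forms, any two tuples differing in at least one variable. Then, uniformly in $Z$,
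$$\E_Z\bigl[w(\sigma_1)\cdots w(\sigma_q)\bigr]=\varrho(Z)^q+o(1).$$
\end{prop}

\subsection{Random grids}
We use $r^d+1$ finite probability spaces. In $\Omega_*$, the forms of the grid are independent and uniform in their boxes. For a cell $\sigma$, the space $\Omega_\sigma$ is obtained by weighting this law by $w(\sigma)$, normalizing, and ordering the points $x_1,\dots,x_k$ of $\Z_\sigma$ at random. We say that $\sigma$ is \emph{marked} in $\Omega_\sigma$.

A \emph{slot} is a random variable of one of two kinds:
\begin{itemize}
\item a subset $\tau$ of a cell, possibly empty, other than the marked cell;
\item a pair $(\tau,x_i)$, with $\tau$ a proper subset of the marked cell.
\end{itemize}
Slots are ordered by inclusion, and $t\wedge t'$ is the common part of $t$ and $t'$. Their possible values are called \emph{flags}. The \emph{type} of a slot or flag records which boxes occur and whether there is a point.

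Let $\nu$ be the probability measure on $\mathcal P$ proportional to $\N x^{-d}\varrho(\{x\})$. On the flags of each type we define a probability measure $\mu$: the point, if there is one, has law $\nu$, and the forms are independent and uniform subject to vanishing there. The same rule defines a measure $\mu_\sigma$ on pairs consisting of a point and a full tuple in the boxes of $\sigma$.

Let $(s_1,\dots,s_k)$ be independent with density proportional to $\phi$, conditioned on $\sum s_i=S$. The density $\beta(s,s')$ of $(s_1,s_2)$ with respect to the product of its marginals is continuous and positive on $[1,2]^2$. Let $\E^0$ refer to $\Omega_*$ together with an independent vector $(s_i)$.

Partition $[1,2]$ into equal intervals whose length tends to $0$ sufficiently slowly. For a function $u(\tau,x)$, let $\bar u(\tau,s)$ be its $\mu$-mean over the $x$ with $s(x)$ in the same interval as $s$ (zero if there are none). For flags without a point put $\bar u=u$.

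\begin{prop}\label{mix}
Let $t,t'$ be slots of one of these spaces. The following hold uniformly for $|u|,|u'|\le1$.
\begin{enumerate}
\item If $t,t'$ contain the same point $x_i$, then $\E[u(t)u'(t')]=\int uu'\,d\mu_\sigma+o(1)$.
\item Otherwise $\E[u(t)u'(t')]=\E^0[\bar u(t)\bar u'(t')]+o(1)$, where $x_i$ is replaced by $s_i$ on the right.
\end{enumerate}
\end{prop}

\begin{proof}
There is nothing to prove for $\Omega_*$. In $\Omega_\sigma$ we condition on the forms outside $\sigma$. Thus we may assume that $t,t'$ involve only proper subsets $\tau,\tau'$ of $\sigma$. Fix the set $Z$ of values of the points occurring in $t,t'$, as in Proposition \ref{corr}. Two applications of Cauchy--Schwarz give
$$\bigl|\E_Z[(w-\varrho(Z))uu']\bigr|^4\le\E_Z\prod_{a,a'\in\{0,1\}}\bigl(w(\sigma^{aa'})-\varrho(Z)\bigr).$$
Here the four tuples share the forms in $\tau\cap\tau'$. The forms in $\tau-\tau'$ depend on $a$, those in $\tau'-\tau$ on $a'$, and the others on $(a,a')$. As $\tau,\tau'\ne\sigma$, the four tuples are distinct. So the right side is $o(1)$.

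Under the uniform law, $Z\subset\Z_\sigma$ has probability $(1+o(1))\prod_{x\in Z}\N x^{-d}$. We sum over $Z$, using the Lang--Weil estimate and the prime ideal theorem. Up to $o(1)$, we may then compute $\E[uu']$ in the following model: one point has law $\nu$, two points have law $\beta\,\nu\otimes\nu$, and the forms are independent and uniform through the points. The choice $u=u'=1$ shows that the excluded sets $Z$ have probability $o(1)$. This proves (1).

For (2), let $t=(\tau,x)$, $t'=(\tau',x')$ and $\tau_0=\tau\cap\tau'$. The cases with fewer points are simpler. Fix $(\tau_0,x)$. Let $u_\p$ be the $\mu$-mean of $u$ given the residues of $\tau-\tau_0$ modulo $\p$, minus the $\mu$-mean of $u$. Residues modulo distinct primes are independent up to $O(y^{-20})$, so $\sum_\p\|u_\p\|_2^2\ll1$.

Let $\p$ be the prime under $x'$. In the model, the density of $(\tau,x,\p)$ with respect to $\mu(\tau,x)/\N\p$ is $O(\N\p^{|\tau|-m}\#\Z_\tau(\cO/\p))$. This has bounded second moment, since $|\tau|\le m$ and the conditions of vanishing at two distinct points are independent. By Cauchy--Schwarz, the mean of $|u_\p|$ in the model is $O(y^{-1/2})$. Hence the mean of $u$ given $(\tau_0,x,x')$ may be replaced by its $\mu$-mean given $(\tau_0,x)$, and likewise for $u'$. Since $u,u'$ are independent given $(\tau_0,x,x')$, we are reduced to $\tau=\tau'=\tau_0$.

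Then $\E[uu']$ is, up to $o(1)$, the uniform average over $\tau$ of $\iint uu'\beta\,d\nu_\tau\,d\nu_\tau$, where $\nu_\tau=\N x^{|\tau|}1_{x\in\Z_\tau}\,\nu$. For any $\tau$ with $|\tau|\le m$ and any fixed interval $I$, independence modulo distinct primes gives $\nu_\tau(s\in I)=\nu(s\in I)+o(1)$ in mean square. In particular, passing from $u$ to $\bar u$ commutes, up to $o(1)$, with the averaging above. As $\beta$ is continuous, (2) follows.
\end{proof}

\subsection{The linear system}
Let $u$ be a real function on flags of the following three sorts: the empty flag, full tuples, and pairs $(\tau,x)$ with $\tau$ a face. Its norm $\|u\|$ is that of $L^2(\mu)$, summed over the types. Put $Du(\sigma,x)=\sum_{\tau}u(\tau,x)$, the sum being over the faces of $\sigma$. On each of our probability spaces define
$$\A u=-u(\emptyset)+\sum_{\sigma\text{ unmarked}}c_\sigma(b)\,u(\sigma)+\sum_{\sigma\text{ marked}}c_\sigma(b)\sum_{i=1}^kDu(\sigma,x_i).$$

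Let $\mathcal G$ be spanned by the functions supported on pairs $(\tau,x)$ with $Du=0$, and by the functions
\begin{equation}\label{gauge}
u(\emptyset)=0,\qquad u(\tau,x)=a_\tau s(x)+a'_\tau,\qquad u(\sigma)=\sum_{\tau\subset\sigma}\bigl(a_\tau S(\sigma)+ka'_\tau\bigr),
\end{equation}
where $a,a'$ are arbitrary functions on faces. Since $c(b)$ is closed and satisfies \eqref{poisson}, the operator $\A$ vanishes on $\mathcal G$.

\begin{lem}\label{coercive}
There are a constant $C$ and a bilinear form $R$, with $|R(u,u')|\le o(1)\|u\|_\infty\|u'\|_\infty$, such that for all $u$
$$\mathrm{dist}(u,\mathcal G)^2\le C\sum_\Omega\E_\Omega(\A u)^2+R(u,u).$$
\end{lem}

\begin{proof}
We first show that, for some $\lambda\in(0,1]$, every function $g$ orthogonal to the affine functions for the law of $s_1$ satisfies
\begin{equation}\label{gap}
\E^0\Bigl(\sum_ig(s_i)\Bigr)^2\ge\lambda k\,\E^0g(s_1)^2 .
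\end{equation}
The left side is the quadratic form of $k(1+(k-1)\beta)$, where $\beta$ acts as a compact integral operator. An element $g$ of the kernel is continuous, and $\sum g(s_i)=0$ whenever $\sum s_i=S$. So $g(s)+g(s')$ depends only on $s+s'$, and $g$ is affine. This gives \eqref{gap}.

Write $\equiv$ for equality modulo forms like $R$. Let $a_\tau s+a'_\tau$ be the orthogonal projection of $\bar u(\tau,\cdot)$ onto the affine functions, and subtract the function \eqref{gauge} from $u$. This operation is linear and bounded on $L^\infty$. It changes neither $\A u$ nor $\mathrm{dist}(u,\mathcal G)$. Afterwards $\bar u(\tau,\cdot)$ is orthogonal to the affine functions, up to $o(1)\|u\|_\infty$. We may also replace $c(b)$ by $c=c(b^0)$.

Put $Y=\sum_\sigma c_\sigma u(\sigma)-u(\emptyset)$, so that $\E_{\Omega_*}(\A u)^2\equiv\E^0Y^2$. For a cell $\sigma$, put $U=Du(\sigma,\cdot)$ and $\bar U(s)=\sum_{\tau\subset\sigma}\bar u(\tau,s)$. Expanding the square and applying Proposition \ref{mix} gives
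$$\E_{\Omega_\sigma}(\A u)^2\equiv kc_\sigma^2\Bigl(\int U^2d\mu_\sigma-\E^0\bar U(s_1)^2\Bigr)+c_\sigma^2\,\E^0\Bigl(\sum_i\bar U(s_i)\Bigr)^2+\E^0\bigl(Y-c_\sigma u(\sigma)\bigr)^2 .$$
The same proposition, applied to one interval of the partition at a time, shows that the first bracket is $\equiv\int(U-\bar U)^2d\mu_\sigma\ge0$. By \eqref{gap}, the first two terms are therefore at least $\lambda kc_\sigma^2\int U^2d\mu_\sigma$, modulo a form like $R$. Moreover $\E^0Y^2$ and the third terms together control every $\E^0u(\sigma)^2$, and then $u(\emptyset)^2$, because no $c_\sigma$ vanishes.

It remains to bound the distance from $u$ to the kernel of $D$. For fixed $x$, let $P_j$ average over the form of colour $j$ through $x$, its box being chosen uniformly. Then $\prod_j(1-P_j)Du=0$, so
$$Du=\sum_jP_j\prod_{i<j}(1-P_i)Du .$$
The $j$-th term does not depend on the form of colour $j$. Hence $Du=Du'$ with $\|u'\|^2\ll\sum_\sigma\int(Du)^2d\mu_\sigma$.
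\end{proof}

The form $R$ is small only on bounded functions. We shall therefore discard a few flags, and we must ensure that the others retain most of their equations.

\begin{lem}\label{prune}
Fix $\epsilon>0$, and let $B_0$ be a set of flags with $\mu(B_0)=o(1)$. For large $y$ there is a set of \emph{kept} flags, disjoint from $B_0$ and containing $\emptyset$, with the following property. For every kept flag $\theta$ and every slot $t$ of its type,
$$\mathbf P(t=\theta)\le2\mu(\theta),\qquad\mathbf P(\text{some slot is not kept}\mid t=\theta)=O(\epsilon).$$
\end{lem}

\begin{proof}
By Proposition \ref{mix}, the law of each slot is within $o(1)$ of $\mu$ in total variation. We add to $B_0$ all $\theta$ for which some ratio $\mathbf P(t=\theta)/\mu(\theta)$ lies outside $[1/2,2]$. Put $C=\max\beta\ge1$. For a function $\psi$ from flags to $[0,1]$, Proposition \ref{mix} also shows that
$$E_{tt'}\psi=\max\bigl(0,\ \E[\psi(t')\mid t]-C\,\E[\psi(t')\mid t\wedge t']\bigr)$$
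has mean $o(1)$, uniformly in $\psi$. By Brouwer's fixed point theorem there is a $\psi$, equal to $1$ on $B_0$, such that for $\theta\notin B_0$
$$\psi(\theta)=\min\Bigl(1,\ \epsilon^{-1}\sum_t\Bigl(\sum_{t'>t}\E[\psi(t')\mid t=\theta]+\sum_{t'}E_{tt'}\psi(\theta)\Bigr)\Bigr).$$
Here $t$ runs over the slots of the type of $\theta$ in all our spaces. Descending induction on the type gives $\int\psi\,d\mu=o(1)$.

Keep $\theta$ if $\psi<1$ on $\theta$ and on all its subflags. In particular $\emptyset$ is kept. Suppose that $t=\theta$ is kept. If $t'\le t$, then $\psi(t')<1$. Otherwise $t'>t\wedge t'$, so $\E[\psi(t')\mid t\wedge t']<\epsilon$, and hence $\E[\psi(t')\mid t]<(C+1)\epsilon$. Thus the conditional probability that $\psi=1$ on some slot is $O(\epsilon)$.
\end{proof}

\begin{prop}\label{nosol}
For large $y$, there is no $u$ with $u(\emptyset)=1$ and $\A u=0$ on all our spaces.
\end{prop}

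\begin{proof}
Let $\delta=o(1)$ be a positive bound for the norm of $R$ on $L^\infty$. By Grothendieck's theorem \cite[Theorem 2.1]{Pi} there are probability measures $\lambda,\lambda'$ on flags with
$$|R(u,u')|\ll\delta\,\|u\|_{L^2(\lambda)}\|u'\|_{L^2(\lambda')} .$$
Let $B_0$ be the set where $\lambda+\lambda'>\delta^{-1/2}\mu$, so that $\mu(B_0)\le2\delta^{1/2}$. Apply Lemma \ref{prune}. For functions supported on kept flags, $|R(u,u)|\ll\delta^{1/2}\|u\|^2$.

Suppose that $u$ exists. Choose $g\in\mathcal G$ so that $u'=(u-g)1_{\text{kept}}$ has minimal norm. Then $u'$ is orthogonal to $\mathcal G$ and $u'(\emptyset)=1$. Moreover $\A u'=0$ whenever all slots are kept. So Lemma \ref{prune} gives $\E_\Omega(\A u')^2\ll\epsilon\|u'\|^2$. By Lemma \ref{coercive}, $\|u'\|^2\ll(\epsilon+\delta^{1/2})\|u'\|^2$. This is absurd for small $\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{symbols}}
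Fix a large $y$. By Proposition \ref{nosol}, the linear form $u\mapsto-u(\emptyset)$ is a real combination $\sum_oa_o(\A u)(o)$ over the outcomes $o$ of our spaces. Let $b_o$ be the grid of $o$, and put $c=\sum_oa_oc(b_o)$. Comparing coefficients, we find three things.
\begin{itemize}
\item $\sum a_o=1$.
\item The contributions of unmarked cells cancel, so $c$ is supported on friable tuples.
\item For each $x$, the restriction $c_x$ of $c$ to the tuples vanishing at $x$ is closed.
\end{itemize}
Let $D$ be the union of the divisors of the grids $b_o$, and let $\alpha=\alpha(c)$. By the first point, the regulator of $\alpha$ is $\gamma|_{X-D}$.

Let $v$ be a valuation of $F(X)$, with centre $x\in\X$. Trivialize $\cO(1)$ at $x$. The image of $\alpha$ under the map attached to $v$ is $\sum c_\sigma\,v(f_1)\wedge\dots\wedge v(f_d)$. Only tuples vanishing at $x$ contribute, and each of them generates the maximal ideal of $\cO_{\X,x}$. Let $v_0$ be the least value of $v$ on that ideal. Since $c_x$ is closed, we may replace each $v(f_j)$ by $v(f_j)-v_0$. Then every term has a zero factor. Hence $\alpha$ is tropically trivial. \qed

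\section{Appendix}

We prove Proposition \ref{corr}. Hecke characters are unitary. The \emph{parameters} of a character are the numbers $|a|,|t|$ attached to its components $z\mapsto(z/|z|)^a|z|^{it}$. A prime $\fP$ of a field $K\supset F$ is \emph{admissible} if it has degree one over $F$ and $y<\N\fP\le y^2$. Put
$$P(\chi)=\sum_{\fP\text{ admissible}}\frac{\chi(\fP)}{\N\fP},\qquad P_0(\N^{it})=\int y^{its}\phi(s)\,ds,$$
and $P_0(\chi)=0$ for all other $\chi$.

Let $Q=\cL^A$, where $A\to\infty$ slowly. By the Siegel--Walfisz theorem for $F$ \cite{Mi}, we can arrange that
\begin{equation}\label{SW}
P(\chi)=P_0(\chi)+O(1/Q)
\end{equation}
for all Hecke characters of $F$ whose conductor and parameters are $Q^{O(1)}$. In the first two subsections $c$ is a fixed constant. The fields $K$ have degree $e$ over $F$, and all discriminants and norms of moduli are at most $y^c$. The residue $\kappa_K$ of $\zeta_K$ at $1$ is then at most $\cL^{O(1)}$.

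\subsection{Products of small primes}
\begin{lem}\label{equi}
There is $j_0=j_0(c,e)$ with the following property. Suppose that \eqref{SW} holds for all characters of $K$ modulo $\fm$ with parameters at most $Q^2$. Fix $j\ge j_0$. Let $\fb$ be a fractional ideal, and let $a_0\in\fb$ be such that $a_0\fb^{-1}$ is prime to $\fm$ and has norm $y^s$, with $j\le s\le2j$. Consider the elements $a\in a_0+\fm\fb$ in a polydisc with centre $a_0$ and radii $\asymp Q^{-1/2}|a_0|_v$. The proportion for which $a\fb^{-1}$ is a product of $j$ admissible primes over distinct primes of $F$ is
$$\frac{\phi^{*j}(s)+o(1)}{j!\,\kappa_K\cL}\prod_{\fP\mid\fm}\Bigl(1-\frac1{\N\fP}\Bigr)^{-1}.$$
\end{lem}

\begin{proof}
Nonzero vectors of the lattice $a_0^{-1}\fm\fb$ have length at least $y^{-s/2e}$. By Minkowski's second theorem it has a basis of length $y^{O(1)-s/2e}$. So there is $j_1=j_1(c,e)$ such that, for $s\ge j_1-1$, lattice points in polydiscs of radii $\gg1/Q$ are asymptotically counted by volume.

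Let $G$ be the id\`ele class group modulo the finite id\`eles that are units congruent to $1$ modulo $\fm$. Give it the Haar measure induced by $K_\infty^\times$. Its norm one subgroup $G^1$ has volume $V\asymp\kappa_K|D_K|^{1/2}\varphi(\fm)$. Let $\pi=\sum\delta_\fP/\N\fP$, summed over admissible $\fP\nmid\fm$. Let $\pi_0$ be the $G^1$-invariant measure with Fourier transform $P_0$. Let $\theta$ be a smooth bump of mass $1$ and width $1/Q$ at $1\in K_\infty^\times$, viewed on $G$.

The lattice point count gives
$$\|\theta*\pi^{*j_1}\|_\infty\ll\frac1{|D_K|^{1/2}\N\fm}\ll\frac{\kappa_K}V .$$
Hence $\theta*\pi^{*j_1}$ has squared $L^2$-norm at most $\cL^{O(1)}/V$, and the same is clear for $\pi_0$. Moreover $\hat\theta(\hat\pi-\hat\pi_0)=O(1/Q)$. For parameters at most $Q^2$ this is the hypothesis, and for larger ones it follows from the decay of $\hat\theta$. For $j>2j_1$, Fourier inversion and Plancherel's theorem give
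$$\|\theta^{*3}*(\pi^{*j}-\pi_0^{*j})\|_\infty\le\cL^{O(1)}/(QV).$$
The density of $\pi_0^{*j}$ is $\phi^{*j}(s)/(\cL V)$. The set of all ideals prime to $\fm$, weighted by the inverse of the norm, has density $\kappa_K\prod_{\fP\mid\fm}(1-1/\N\fP)/V$. Approximating the polydisc from both sides by combinations of translates of $\theta^{*3}$ gives the stated ratio. Two factors over the same prime of $F$ have $\pi\otimes\pi$-mass $O(1/y)$. Such products are therefore negligible, by the bound above applied to the other $j-2$ factors.
\end{proof}

\subsection{Hecke characters in a family}
Call $K,K'$ \emph{independent} if their Galois closures over $F$ have group $S_e$ and distinct quadratic subfields. These closures are then linearly disjoint. Call characters $\chi,\chi'$ of $K,K'$ \emph{related} if their pull-backs to $KK'$ differ by some $\N^{it}$.

\begin{lem}\label{descend}
If $K,K'$ are independent and $\chi,\chi'$ have the same pull-back to $KK'$, then both are pull-backs of one character $\psi$ of $F$. This character is determined by $\chi$.
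\end{lem}

\begin{proof}
Let $H,H'$ be the subgroups of the Weil group $W_F$ attached to $K,K'$, and $H_0,H_0'$ those attached to their Galois closures. Then $W_F=H_0H_0'$. The common restriction of $\chi,\chi'$ to $H_0\cap H_0'$ is $W_F$-invariant. So $(a,a')\mapsto\chi([a,a'])$ is bimultiplicative on $H_0\times H_0'$. It is trivial for $a'\in H\cap H_0'$. It is therefore trivial, since $S_{e-1}$ normally generates $S_e$. Now $\psi(aa')=\chi(a)\chi'(a')$ is the required character. Uniqueness follows from the same normal generation.
\end{proof}

\begin{lem}\label{sieve}
Let $K_1,\dots,K_J$ be pairwise independent, with pairwise unrelated characters $\chi_i$ of parameters at most $Q^2$. If $|P(\chi_i)|\ge1/Q$ for all $i$, then $J\le Q^{O(1)}$.
\end{lem}

\begin{proof}
Let $a_i(\p)$ be the sum of $\chi_i(\fP)$ over the primes of degree one above $\p$. Extend $a_i$ multiplicatively to squarefree ideals $\fa$ of $\cO$. Fix a large integer $j$ and a smooth $U\ge1_{[j,2j]}$ supported in $[j-1,2j+1]$. Expanding $P(\chi_i)^j$ and applying Cauchy--Schwarz gives
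$$J^2Q^{-2j}\ll\sum_{i,i'}\Bigl|\sum_\fa\frac{a_i(\fa)\overline{a_{i'}(\fa)}}{\N\fa}\,U\Bigl(\frac{\log\N\fa}\cL\Bigr)\Bigr| .$$
The diagonal terms are at most $\cL^{O(1)}$. For $i\ne i'$, the series $\sum a_i\overline{a_{i'}}(\fa)\N\fa^{-s}$ is the product of an entire Hecke $L$-function of $K_iK_{i'}$ and an Euler product that is at most $y^{O(1)}$ on $\Re s\ge3/4$. Shift the contour to $\Re s=3/4$ and use the convexity bound. The corresponding term is $\ll y^{O(1)-(j-1)/4}$, which is $O(1/y)$ for large $j$. So $J\ll Q^{2j}\cL^{O(1)}$.
\end{proof}

From now on $\tau$ denotes the face formed by the $m$ linear forms, and $K_\tau$ the algebra of the generic fibre of $\Z_\tau$.

\begin{lem}\label{good}
There are a set $\Psi$ of at most $Q^{O(1)}$ characters of $F$, of conductor $y^{O(1)}$, and a set of \emph{good} faces $\tau$, of probability $1-o(1)$ for every $\E_Z$, with the following properties. If $\tau$ is good, then $\Z_\tau$ is finite over $\cO$ and $K_\tau$ is a field. Moreover, fix $C_1$, and let $\fm\subset\cO$ be divisible by $W$ and by the primes ramified in $K_\tau$. Suppose that no member of $\Psi$ has a conductor of norm greater than $Q^{C_1}$ dividing $\fm^2$. Then $(K_\tau,\fm)$ satisfies the hypothesis of Lemma \ref{equi}.
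\end{lem}

\begin{proof}
Choose a maximal family $(K_i,\chi_i)$ as in Lemma \ref{sieve}. Let $\Psi$ consist of the trivial character and of the characters of $F$ that pull back to some $\chi_i$. Call $\tau$ good if the following three conditions hold.

(a) \emph{$\Z_\tau$ is finite over $\cO$.} This fails at $\p$ only if all coefficients of the Chow form of $\X$, specialized at $\tau$, vanish modulo $\p$. As the Chow form is irreducible, this is a condition of codimension at least $2$. It never holds for $\p\mid W$, and it has probability $O(1/y)$ at the primes under $Z$. By Ekedahl's sieve \cite{Ek}, the other primes contribute $o(1)$.

(b) \emph{$K_\tau$ has Galois group $S_e$ and is independent of every $K_i$.} The geometric monodromy group of the family $\Z_\tau$ is $S_e$. The Frobenius classes at the primes of norm in $[\cL^{1/3},\cL^{1/2}]$ are therefore asymptotically uniform. They are jointly independent, since the product of these primes is $y^{o(1)}$. The probability of missing a conjugacy class, or of having a prescribed quadratic subfield, is $O(\exp(-\cL^{1/3}))$.

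(c) \emph{For $\psi\in\Psi$ and $|t|\le Q^3$, the value of $P$ on $\psi\N^{it}$ changes by at most $1/Q$ under pull-back to $K_\tau$.} With $O(1)$ exceptions, the number of admissible primes above $\p$ is a bounded function of $\tau$ modulo $\p$. Its mean is $1+O(y^{-1/2})$ by the Lang--Weil estimate. Pairwise independence shows that the change has mean square $O(1/y)$. It suffices to test $Q^{O(1)}$ pairs $(\psi,t)$.

Let $\tau$ be good and let $\chi$ be a character modulo $\fm$ with parameters at most $Q^2$. We may assume that $|P(\chi)|\ge1/Q$ or that $\chi=\N^{it}$. By maximality and Lemma \ref{descend}, $\chi$ is the pull-back of $\psi\N^{it}$ with $\psi\in\Psi$ and $|t|\le Q^3$. At primes dividing $\fm$, the character $\psi$ is trivial on $e$-th powers of units congruent to $1$ modulo $\fm$. Elsewhere it is unramified. Its conductor therefore divides $\fm^2$, and so has norm at most $Q^{C_1}$. We conclude by (c) and by \eqref{SW} for $F$.
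\end{proof}

\subsection{Proof of Proposition \ref{corr}}
The exceptional primes are those dividing the conductor of a member of $\Psi$. For $\sigma=(\tau,g)$ friable with $\tau$ good, put
$$w(\sigma)=\frac{k!\,\kappa_{K_\tau}\cL}{\phi^{*k}(S)}\prod_{\fP\mid W}\Bigl(1-\frac1{\N\fP}\Bigr).$$
Put $w=0$ otherwise. Since $w\le\cL^{O(1)}$, we may ignore events of probability $O(Q^{-\delta})$ with $\delta>0$ fixed.

For good $\tau$, choose homogeneous coordinates $z_\tau$ over $K_\tau$ for the corresponding point. Let $\fa_\tau$ be the fractional ideal they generate. The ideal $g(z_\tau)\fa_\tau^{-N}$ is integral, prime to $W$, and of norm $y^{S(\sigma)}$. The tuple is friable exactly when this ideal is a product of $k$ admissible primes over distinct primes of $F$.

\emph{The modulus.} At most four faces $\tau$ occur. Let $z_1,z_2,\dots$ be their geometric points; there are at most $N$ of them. Choose linear forms $X_0,X_1$ with nonconstant ratio on $X$. The product of the Chow forms specialized at $(\tau,\xi_0X_1-\xi_1X_0)$ is a binary form in $\xi_0,\xi_1$. Its discriminant $\Delta$ is a nonzero homogeneous polynomial in the coefficients of the linear forms. Put
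$$\fm=W\Delta\prod_{x\in Z}\p_x .$$
This ideal is divisible by the ramified primes. We use the modulus $\fm^2$. This fixes the constant $c$, independently of $h$. We take $h$ so large that $k-2\ge j_0$ and that $y^h$ exceeds the quantities $y^{O(1)}$ below.

A given ideal $\mathfrak q$ prime to the $\p_x$ divides $\fm^4$ with probability at most $\cL^{O(1)}\min(\N\mathfrak q,y)^{-\delta}$, for some $\delta>0$. To see this, count the zeros of $\Delta^4$ modulo a prime factor of $\mathfrak q$ of norm greater than $y$, or else modulo a divisor of norm between $\min(\N\mathfrak q,y)$ and $y^2$. With $C_1$ large, we may thus assume that Lemma \ref{good} applies to $\fm^2$. We may also assume that $|\Delta|\ge Q^{-1/10}y^{100\deg\Delta}$, and that each $\Z_\tau$ is \'etale at the points of $Z$. These points then define primes $\fP_x$ of $K_\tau$. Put $\fb_\tau=\fa_\tau^N\prod_{x\in Z}\fP_x$.

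\emph{Interpolation.} Fix such linear forms, with all faces good. The forms of degree $N$ are independent, so we may treat one of them, $g$, occurring in $q'$ of the tuples.

At a given place, normalize all $z_i$ to have norm $1$. Multiply $\prod_{j\ne i}(X_0(z_j)X_1-X_1(z_j)X_0)$ by a power of a coordinate that is largest at $z_i$, so as to obtain a form of degree $N$. It vanishes at $z_j$ for $j\ne i$. Its absolute value at $z_i$ is at least that of $\Delta$ at a finite place, and is $\gg Q^{-1/10}$ at infinity. Hence every vector $(a_\tau)\in\bigoplus\fm^2\fb_\tau$ is the vector of values of a form $g'\equiv0\pmod\fm$. The lattice of such forms with zero values has a basis of size $y^{O(1)}$. So if
$$|a_\tau|_v\le Q^{-1/2}y^h\|z_\tau\|_v\qquad\text{for all }v\mid\infty,$$
we can take $\|g'\|\ll Q^{-1/3}y^h$.

Translating $g$ by $g'$ preserves its congruence conditions and changes the required expectation by $o(1)$. Average over all these vectors $(a_\tau)$. The average factors over the faces, and Lemma \ref{equi} applies with $j=k-|Z|$ whenever $g(z_\tau)\fb_\tau^{-1}$ is prime to $\fm$. Failure of this coprimality forces $w=0$, except at the $O(1)$ primes of $\fm$ of norm greater than $y$, where it has probability $O(1/y)$. Coprimality is automatic at $\p\mid W$. At the other $\p\mid\fm$ it holds with probability $1-O(1/\N\p)$, and these events are independent up to a negligible error. The expectation over $g$ is therefore
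$$\bigl(\varrho(Z)^{q'}+o(1)\bigr)\prod_{\p\mid\fm,\ \p\nmid W}\bigl(1+O(1/\N\p)\bigr)+o(1).$$

\emph{The local factors.} It remains to see that $\prod_{\p\mid\Delta,\,\p\nmid W}(1+C/\N\p)$ has mean $1+o(1)$ for any fixed $C$. Expand it as a sum over squarefree ideals $\fa\mid\Delta$. Those of norm greater than $y$ contribute $y^{-1+o(1)}$, by the divisor bound. Each of the others divides $\Delta$ with probability $O(\N\fa^{-1/2})$, and has norm at least $\omega$ unless it is trivial. The nontrivial terms thus contribute $o(1)$. Since the faces are good with probability $1-o(1)$, the proposition follows. \qed

\end{document}
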